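# Approximating $k$-Clique within $k^{1-\varepsilon}$ is W[1]-hard

Claude

*Autonomous unpublished manuscript*

## Abstract

For every $\varepsilon>0$, we prove that it is W[1]-hard to distinguish graphs with a clique of size $k$ from graphs with no clique of size $k^{\varepsilon}$. The best previous inapproximability ratio under $\mathrm{FPT}\ne\mathrm{W}[1]$ was $k^{o(1)}$, and no fixed power of $k$ was known to be hard. The new exponent is optimal, since a single vertex is a $k$-approximation.

The reduction is deterministic and elementary. As in Lin's reduction for parameterized Set Cover, we compose a gap-free instance with a threshold gadget that is independent of the instance. We obtain the same ratio for Independent Set, Set Packing, Induced Matching in bipartite graphs, and all W[1]-hard cases of the Khot–Raman dichotomy for hereditary properties. We also show that the overhead of our gadget is optimal up to a constant factor.

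## 1. Introduction

Let $\omega(G)$ be the clique number of an $n$-vertex graph $G$. Deciding whether $\omega(G)\ge k$ is W[1]-complete with parameter $k$ [DF95]. An *FPT approximation with ratio $\rho(k)$* runs in time $f(k)n^{O(1)}$, for a computable $f$, and finds a clique of size at least $k/\rho(k)$ whenever $\omega(G)\ge k$. Which ratios are achievable is one of the basic questions of parameterized approximation [Mar08]. In the classical setting, ratio $n^{1-\varepsilon}$ is NP-hard [Hås99, Zuc07].

### Previous results

| Assumption | Ratio ruled out | Source |
|---|---|---|
| Gap-ETH | every $o(k)$ | Chalermsook et al. [CCK+17] |
| ETH | some function $k^{1-o(1)}$ | Lin, Ren, Sun, Wang [LRSW23] |
| $\mathrm{FPT}\ne\mathrm{W}[1]$ | every constant | Lin [Lin21] |
| $\mathrm{FPT}\ne\mathrm{W}[1]$ | $k^{o(1)}$ | Karthik and Khot [KK22] (randomized reduction); Chen, Feng, Laekhanukit, Liu [CFLL23] |
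| $\mathrm{FPT}\ne\mathrm{W}[1]$ | $k^{1-\varepsilon}$ for every $\varepsilon>0$ | **this paper** |

The reduction of [CFLL23] creates the gap $q^k$ versus $q^{k-1}$. In terms of the new parameter $K=q^k$, its ratio is $K^{1/k}$. Thus even an FPT approximation with ratio $k^{0.01}$ was not known to imply $\mathrm{FPT}=\mathrm{W}[1]$.

The first two rows use stronger assumptions. Moreover, subexponential algorithms for 3-SAT were reported in October 2026 (see [Mol26]), and if correct they refute both assumptions. Nothing below depends on those reports.

### New results

**Theorem 1.** Fix an integer $r\ge2$. There are a computable function $f$ and a deterministic algorithm with the following behavior. Given an $n$-vertex graph $G$ and $k\ge3$, it runs in time $f(k)n^{O(r)}$. It outputs an integer $h>k$, depending only on $k$ and $r$, and a graph $H$ with at most $f(k)n^{8r+1}$ vertices, such that

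- if $\omega(G)\ge k$, then $\omega(H)=h^r$;
- if $\omega(G)<k$, then $\omega(H)\le h+k$.

Consequently, for every fixed $\varepsilon\in(0,1)$, distinguishing $\omega(H)\ge K$ from $\omega(H)<K^\varepsilon$ is W[1]-hard with parameter $K$. Unless $\mathrm{FPT}=\mathrm{W}[1]$, Clique has no FPT approximation with ratio $k^{1-\varepsilon}$.

**Theorem 2.** For every fixed $\varepsilon\in(0,1)$, distinguishing $\mathrm{OPT}\ge k$ from $\mathrm{OPT}<k^\varepsilon$ is W[1]-hard with parameter $k$ for each of the following problems.

1. Independent Set and Set Packing.
2. Finding a largest induced subgraph in $\Pi$, where $\Pi$ is any fixed hereditary class that contains all edgeless graphs but not all complete graphs, or vice versa.
3. Induced Matching in bipartite graphs.

The classes in item 2 are those for which Khot and Raman proved the exact problem W[1]-hard [KR02]. The exact problem in item 3 is W[1]-hard by [MS09]. Inapproximability for both items was proved under Gap-ETH in [CCK+17].

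Theorem 1 settles the approximability question for all ratios $k^c$ with constant $c$. It does not rule out *every* ratio $o(k)$, which is the strongest form of the question ([KLM19, Open Question 9.2], [CFLL23, Open Problem 1]). Section 6 shows that gadgets of our type with bounded overhead cannot go beyond polynomial gaps.

### Method and credit

The key idea of [Lin19] is to place the whole gap in a gadget that is independent of the hard instance. That gadget is built from a table of well-separated strings, and its threshold property comes from a pigeonhole collision. A separate composition step transfers the threshold to the instance. Our reduction has a similar structure, with a new gadget and a composition suited to cliques.

Our gadget stores $s$ messages in $K$ linear sketches. For each message, any $h+1$ sketches include two that together determine it. The messages will be the $\binom k2$ edges of a purported clique. To keep the reduction FPT, a sketch may be longer than one message only by a constant factor, independent of $s$.

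Earlier reductions [Lin21, KK22, CFLL23] use the Hadamard sketches $\sum_j u_jy_j$ for $u\in\mathbb F_q^s$, and decode by subtracting two of them. To isolate $y_j$, the two coefficient vectors must agree in the other $s-1$ positions. This forces $h=K^{1-1/s}$.

We instead use many linear combinations in each sketch, and read all their coefficients from one table on the cube $\mathbb Z_d^s$. If two tables agree on a single hyperplane, which is only a $1/d$ fraction of the cube, then all unwanted messages cancel in a $1/d$ fraction of the combinations. This suffices to recover the remaining message.

The pattern of shifts and hyperplanes is the one used in zigzag storage codes [TWB13], applied here to coefficients rather than data. Splitting messages into exponentially many pieces is also familiar from private information retrieval [SJ17]. Our graph is a consistency graph in the style of [FGLSS96], and its cross-check resembles that of verifiable secret sharing [BGW88]. As in [CFLL23], linear independence replaces local testing.

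## 2. The gadget

**Definition.** An *$(s,L,b,K,h)$-gadget* over a field $\mathbb F$ is a family of linear maps
$$W_u:(\mathbb F^L)^s\to\mathbb F^b\qquad(u\in U,\ |U|=K)$$
satisfying condition (T) below. Say that a pair of distinct indices $\{u,v\}$ *reveals* $j\in[s]$ if, for all $y=(y_1,\dots,y_s)$,
$$W_uy=W_vy=0\quad\Longrightarrow\quad y_j=0 .$$

> **(T)** For every $j\in[s]$, every set of $h+1$ indices contains a pair that reveals $j$.

The *overhead* of the gadget is $b/L$.

**Lemma 3.** Let $r\ge2$ and $s\ge3$. Put $d=2r$ and $M=d^s$, and let $q$ be the least prime with $q\ge M$. Set
$$L=M/2,\qquad b=dM=4rL,\qquad h=q^{M/d},\qquad K=q^{M/2}=h^r .$$
For every prime $p\ge K$, an $(s,L,b,K,h)$-gadget over $\mathbb F_p$ can be constructed in time polynomial in $K$ and $\log p$.

The overhead $4r$ does not depend on $s$. We will also use the immediate bounds $h\ge M>s$ and $K\ge M^2\ge dM$.

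*Proof.* Let $\Omega=\mathbb Z_d^s$, with unit vectors $e_1,\dots,e_s$.

**The indices.** Identify the $M$ points of $\Omega$ with distinct elements of $\mathbb F_q$ in any way. Let $U$ be the set of functions $\Omega\to\mathbb F_q$ obtained by evaluating polynomials of degree less than $M/2$. This is a Reed–Solomon code. It has $K$ members, and any two differ at more than $M/2$ points.

From now on, regard the values $0,\dots,q-1$ of these functions as elements of $\mathbb F_p$. We use only that distinct values remain distinct, which holds because $p\ge q$.

**The maps.** Index the $b=dM$ output coordinates by pairs $(a,t)\in\Omega\times\mathbb Z_d$. Since $p\ge dM$, we can choose distinct elements $\theta_{a,t}\in\mathbb F_p$. View each $y_i\in\mathbb F_p^L$ as the coefficient vector of a polynomial of degree less than $L$. Define
$$(W_uy)_{a,t}=\sum_{i=1}^s u(a+te_i)\,y_i(\theta_{a,t}). \tag{1}$$
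This is linear in $y$, and the matrices can be written down in the stated time.

**The threshold.** Fix $j\in[s]$ and a set of $h+1$ indices. The hyperplane
$$\Omega_j=\{a\in\Omega:a_j=0\}$$
has $M/d$ points. Members of $U$ therefore have at most $q^{M/d}=h$ different restrictions to $\Omega_j$. Hence the set contains distinct $u,v$ that agree on $\Omega_j$. We show that $\{u,v\}$ reveals $j$.

Suppose $W_uy=W_vy=0$. Let $a\in\Omega_j$ and $t\in\mathbb Z_d$. For every $i\ne j$, the point $a+te_i$ lies in $\Omega_j$, so $u(a+te_i)=v(a+te_i)$. Subtracting (1) for $v$ from (1) for $u$ leaves
$$\bigl(u(a+te_j)-v(a+te_j)\bigr)\,y_j(\theta_{a,t})=0. \tag{2}$$

The map $(a,t)\mapsto a+te_j$ is a bijection from $\Omega_j\times\mathbb Z_d$ onto $\Omega$. Since $u$ and $v$ differ at more than $M/2=L$ points, the first factor in (2) is nonzero for more than $L$ pairs $(a,t)$. Thus $y_j$ has more than $L$ distinct roots. Its degree is less than $L$, so $y_j=0$. ∎

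## 3. The composition

A *lookup instance* over $\mathbb F=\mathbb F_p$ consists of matrices $J_1,\dots,J_s\in\mathbb F^{L\times m}$ and explicitly listed sets $S_1,\dots,S_s\subseteq\mathbb F^{L\times D}$. A *solution* is a matrix $X\in\mathbb F^{m\times D}$ with
$$J_jX\in S_j\quad\text{for every }j\in[s].$$

**Lemma 4.** Suppose we are given a lookup instance and an $(s,L,b,K,h)$-gadget over $\mathbb F_p$, with $p\ge K$. In time polynomial in the input and output sizes, we can construct a graph $H$ with $Kp^{bD+m}$ vertices such that

- if the instance has a solution, then $\omega(H)=K$;
- otherwise, $\omega(H)\le h+D$.

*Proof.* For $u\in U$, define $A_u\in\mathbb F^{b\times m}$ by
$$A_ux=W_u(J_1x,\dots,J_sx)\qquad(x\in\mathbb F^m).$$

Suppose $\{u,v\}$ reveals $j$. Then the linear map $y\mapsto y_j$ vanishes on the kernel of $y\mapsto(W_uy,W_vy)$, so it factors through that map. Hence there are matrices $R^j_{u,v},R^j_{v,u}\in\mathbb F^{L\times b}$ with
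$$R^j_{u,v}W_uy+R^j_{v,u}W_vy=y_j\quad\text{for all }y.$$
Fix one such choice for each unordered pair and each $j$ that it reveals. Gaussian elimination decides which pairs reveal $j$ and finds these matrices. They satisfy
$$R^j_{u,v}A_u+R^j_{v,u}A_v=J_j. \tag{3}$$

Since $p\ge K$, we can choose distinct $\xi_u\in\mathbb F$ for $u\in U$. Put
$$z_u=(1,\xi_u,\dots,\xi_u^{D-1})^{\mathsf T}.$$
By the Vandermonde determinant, any $D$ of these vectors form a basis of $\mathbb F^D$.

**The graph.** The vertices of $H$ are all triples
$$(u,B,c)\in U\times\mathbb F^{b\times D}\times\mathbb F^m.$$
We call $u$ the *index* of the vertex. Two vertices $(u,B,c)$ and $(v,B',c')$ are adjacent if and only if $u\ne v$ and both of the following hold:

- **(E1)** $Bz_v=A_uc'$ and $B'z_u=A_vc$.
- **(E2)** $R^j_{u,v}B+R^j_{v,u}B'\in S_j$ for every $j$ revealed by $\{u,v\}$.

These conditions are symmetric in the two vertices, and the size and time bounds are immediate. The vertices of a clique have distinct indices, so $\omega(H)\le K$.

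**Completeness.** Let $X$ be a solution. Consider the $K$ vertices $(u,A_uX,Xz_u)$ for $u\in U$. Any two satisfy (E1), because $(A_uX)z_v=A_u(Xz_v)$. They satisfy (E2), because (3) gives
$$R^j_{u,v}A_uX+R^j_{v,u}A_vX=J_jX\in S_j.$$
So they form a clique.

**Soundness.** Suppose $H$ has a clique with $h+D+1$ vertices. Choose $D$ of them, say $(v_i,B_i,c_i)$ for $i\in[D]$, and call them *anchors*. Since $z_{v_1},\dots,z_{v_D}$ is a basis, there is a unique $X\in\mathbb F^{m\times D}$ with
$$Xz_{v_i}=c_i\qquad(i\in[D]).$$

Let $(u,B,c)$ be any of the other $h+1$ vertices. It is adjacent to every anchor, so (E1) gives
$$Bz_{v_i}=A_uc_i=A_uXz_{v_i}\qquad(i\in[D]).$$
Thus $B$ and $A_uX$ agree on a basis, and $B=A_uX$.

Now fix $j\in[s]$. By (T), two of these $h+1$ vertices have indices $u,v$ that reveal $j$. Their second components are $A_uX$ and $A_vX$. They are adjacent, so (3) and (E2) give
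$$J_jX=R^j_{u,v}A_uX+R^j_{v,u}A_vX\in S_j .$$
This holds for every $j$ with the same $X$. Hence $X$ is a solution. ∎

## 4. Proof of Theorem 1

Let $s=\binom k2$, so that $s\ge k\ge3$. Take $M,L,b,h,K$ from Lemma 3. These numbers depend only on $k$ and $r$, and $h>s\ge k$. Put
$$\ell=L/2,\qquad D=k,\qquad m=k\ell .$$
Here $\ell$ is an integer because $8$ divides $M$. Also $b=8r\ell$.

**The field.** Let $p$ be the least prime that is at least $\max\{K,\lceil n^{1/(\ell D)}\rceil\}$. By Bertrand's postulate, $p\le 2Kn^{1/(\ell D)}$. So $p$ can be found by trial division within the time bound, and
$$n\le p^{\ell D}\le(2K)^{\ell D}\,n. \tag{4}$$
Fix an injection $\mathrm{enc}:V(G)\to\mathbb F_p^{\ell\times D}$, for example by writing vertex numbers in base $p$.

**The lookup instance.** View $X\in\mathbb F_p^{m\times D}$ as a vertical stack of blocks $X_1,\dots,X_k\in\mathbb F_p^{\ell\times D}$. Enumerate the pairs $\alpha<\beta$ in $[k]$ as $(\alpha_j,\beta_j)$ for $j\in[s]$. Let $J_j$ be the matrix that selects the rows of blocks $\alpha_j$ and $\beta_j$:
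$$J_jX=\begin{pmatrix}X_{\alpha_j}\\X_{\beta_j}\end{pmatrix}.$$
For every $j$, let $S_j$ be the set
$$S=\left\{\begin{pmatrix}\mathrm{enc}(w)\\ \mathrm{enc}(w')\end{pmatrix}:\ (w,w')\text{ is an ordered pair of adjacent vertices of }G\right\}.$$

A matrix $X$ is a solution exactly when its blocks encode $k$ pairwise adjacent vertices. Such vertices are distinct because $G$ has no loops. So a solution exists if and only if $\omega(G)\ge k$.

**The output.** Apply Lemma 4 with the gadget of Lemma 3. We obtain $\omega(H)=K=h^r$ if $\omega(G)\ge k$, and $\omega(H)\le h+k$ otherwise. By (4),
$$|V(H)|=Kp^{bD+m}=K\bigl(p^{\ell D}\bigr)^{8r+1}\le K(2K)^{\ell k(8r+1)}\cdot n^{8r+1}.$$
The factor in front of $n^{8r+1}$ is a computable function of $k$ and $r$. This gives the size and time bounds.

**The gap.** Given $\varepsilon\in(0,1)$, take $r=\lceil2/\varepsilon\rceil$. Then
$$h+k<2h\le h^2=K^{2/r}\le K^\varepsilon.$$
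Thus $(G,k)\mapsto(H,K)$ is a deterministic many-one FPT reduction from Clique to the gap problem.

An approximation with ratio $K^{1-\varepsilon}$ returns a clique of size at least $K^\varepsilon$ in the first case. No such clique exists in the second case. It would therefore decide Clique in FPT time. ∎

## 5. Proof of Theorem 2

### Items 1 and 2

Let $H$ be the graph from Theorem 1, with $K=h^r$, and let $\overline H$ be its complement. Independent sets of $\overline H$ are cliques of $H$, which gives the result for Independent Set.

For Set Packing, represent each vertex of $\overline H$ by the set consisting of that vertex and its incident edges. Two such sets are disjoint exactly when the two vertices are nonadjacent. So packings correspond to independent sets.

For item 2, suppose $\Pi$ contains all edgeless graphs but not the complete graph on $t$ vertices. Use $\overline H$ with $r=\lceil2t/\varepsilon\rceil$.

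If $\omega(G)\ge k$, then $\overline H$ has an edgeless induced subgraph on $K$ vertices, and this subgraph lies in $\Pi$.

Otherwise, an induced subgraph of $\overline H$ that lies in $\Pi$ has no clique of size $t$ and no independent set of size $h+k+1$. The Erdős–Szekeres bound on Ramsey numbers states that $R(x,y)\le\binom{x+y-2}{x-1}$ [ES35]. So the subgraph has fewer than
$$\binom{h+k+t-1}{t-1}\le(h+k+1)^{t-1}\le h^{2t}\le K^\varepsilon$$
vertices. The opposite type of class follows by complementation.

### Item 3

We use the graph-product argument of [CLN13]. To apply it with a bounded parameter, we first make the lookup sets Sidon sets.

A subset $T$ of an abelian group is *Sidon* if $\sigma_1+\sigma_2=\sigma_3+\sigma_4$, with all $\sigma_i\in T$, implies $\sigma_1\in\{\sigma_3,\sigma_4\}$. The set $\{0\}$ is Sidon. So is any subset of $\{(Y,Y^2):Y\in\mathbb E\}$ for a field $\mathbb E$ of odd characteristic. Indeed, the sum and the sum of squares of two elements determine their product, and hence their unordered pair.

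A *Sidon test* on a pair $(x,y)$ is a condition $\varphi(x)+\psi(y)\in T$, where $T$ is Sidon and $\varphi,\psi$ are arbitrary maps.

**Claim.** For a Sidon test, there are no $x_1,\dots,x_4,y_1,\dots,y_4$ such that $(x_i,y_{i'})$ passes exactly when $i\ne i'$.

*Proof.* Suppose there are, and write $\varphi_i=\varphi(x_i)$ and $\psi_i=\psi(y_i)$. The pattern of passes forces the $\varphi_i$ to be distinct, and likewise the $\psi_i$. All four bracketed terms in
$$(\varphi_1+\psi_3)+(\varphi_2+\psi_4)=(\varphi_1+\psi_4)+(\varphi_2+\psi_3)$$
lie in $T$. Hence $\psi_3=\psi_4$ or $\varphi_1=\varphi_2$, a contradiction. ∎

**A modified instance.** Let $r=\lceil3/\varepsilon\rceil$. Repeat Section 4 with
$$\ell=L/4,\qquad D=s,\qquad m=(k+2s)\ell,$$
choosing $p$, $\mathrm{enc}$ and $S$ by the same rules. Again $\ell$ is an integer, and $p$ is odd.

The matrix $X$ now has the blocks $X_1,\dots,X_k$ and additional blocks $Z_1,\dots,Z_s\in\mathbb F_p^{2\ell\times D}$. Let $J_j$ select $X_{\alpha_j}$, $X_{\beta_j}$ and $Z_j$. Identify $\mathbb F_p^{2\ell\times D}$ linearly with the field of order $p^{2\ell D}$. By (4), this field can be constructed by exhaustive search in FPT time. Set
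$$S_j=\{(Y,Y^2):Y\in S\},$$
with the two components stacked vertically.

Each $Z_j$ occurs in only one lookup, so a solution still exists exactly when $\omega(G)\ge k$. Lemma 4 gives a graph $H$ with $\omega(H)=K$ in that case, and $\omega(H)\le h+s<h^2$ otherwise. Since $bD+m\le(16r+3)\ell D$, inequality (4) shows that the construction takes FPT time.

Call two vertices of $H$ *compatible* if they are equal or adjacent. For a fixed ordered pair of indices $(u,v)$, compatibility is a conjunction of at most $s+1$ Sidon tests:

- If $u=v$, compatibility is equality, which is one test with $T=\{0\}$.
- If $u\ne v$, then (E1) is the single test $(Bz_v,\,-A_vc)+(-A_uc',\,B'z_u)\in\{0\}$. Condition (E2) contributes at most $s$ tests, with $T=S_j$.

**The bipartite graph.** Call two tuples in $V(H)^r$ compatible if they are compatible in every coordinate. Let $\Gamma$ be the bipartite graph with a copy of $V(H)^r$ on each side. Join a left tuple $x$ to a right tuple $y$ if $x=y$ or if $x$ and $y$ are incompatible. Since $r$ is fixed, $\Gamma$ can be built in FPT time.

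If $Q$ is a $K$-clique of $H$, the edges $(x,x)$ for $x\in Q^r$ form an induced matching of size $K^r$.

Now suppose $\omega(G)<k$, and take any induced matching of $\Gamma$. The left end of one matching edge is compatible with the right end of every other matching edge. We count two kinds of edges.

- *Edges $(x,x)$.* Their tuples are pairwise compatible, so in each coordinate they project to a clique of $H$. There are at most $\omega(H)^r<K^2$ such edges.
- *Edges $(x,y)$ with incompatible ends.* Label each such edge by a coordinate $\tau$ where compatibility fails, the indices of $x_\tau$ and $y_\tau$, and a test that fails. There are at most $rK^2(s+1)$ labels. By the Claim, each label occurs at most three times.

Since $M=(2r)^s\ge r(s+1)$ and $K\ge M^2\ge4M$, the matching has fewer than
$$\bigl(1+3r(s+1)\bigr)K^2\le K^3\le(K^r)^\varepsilon$$
edges. This proves item 3, with parameter $K^r$. ∎

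## 6. The overhead is optimal

Lemma 3 achieves $K=h^r$ with overhead $4r$. We show that overhead $\Omega(r)$ is necessary for large $s$, even for nonlinear or randomized sketches. Write $\mathsf H$ for entropy and $\mathsf I$ for mutual information, in any fixed unit.

**Theorem 5.** Let $C,h\ge1$ be integers, and let $s\ge4(C+1)(2C+1)$. Let $X_1,\dots,X_s$ and $(Y_u)_{u\in U}$ be finitely valued random variables, with $|U|=K$. Assume that

- the $X_j$ are independent, and $\mathsf H(X_j)=1$ for every $j$;
- $\mathsf H(Y_u)\le C$ for every $u$;
- for every $j$, every set of $h+1$ indices contains distinct $u,v$ with $\mathsf H(X_j\mid Y_u,Y_v)=0$.

Then $K\le(2h)^{2C+2}$.

*Proof.* We construct sets $U_i\subseteq U$ and random variables $Z_i$, for $0\le i\le2C+1$, such that
$$\mathsf H(Z_i)\le i(C+1),\qquad \mathsf H(Y_v\mid Z_i)\le C-i/2\quad(v\in U_i), \tag{5}$$
and such that $|U_i|\le2h(|U_{i+1}|+1)$ for $i\le 2C$. Start with $U_0=U$ and $Z_0$ constant.

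Let $i\le2C$. If $U_i$ is empty, take $U_{i+1}=\emptyset$ and $Z_{i+1}=Z_i$. Otherwise, for each $v\in U_i$, independence of the $X_j$ gives
$$\sum_{j=1}^s\mathsf I(X_j;Y_v,Z_i)\le\mathsf H(Y_v,Z_i)\le(i+1)(C+1)\le s/4 .$$
So for each $v$, at least half of the terms are at most $1/2$. By averaging, there are $j\in[s]$ and $U'\subseteq U_i$ with $|U'|\ge|U_i|/2$ such that
$$\mathsf H(X_j\mid Y_v,Z_i)\ge1/2\qquad(v\in U').$$

Join distinct $u,v\in U'$ when $\mathsf H(X_j\mid Y_u,Y_v)=0$. This graph has independence number at most $h$. Hence some vertex $u$ has at least $|U'|/h-1$ neighbors. Let $U_{i+1}$ be its neighborhood, and put $Z_{i+1}=(Z_i,Y_u,X_j)$.

The required bounds on $|U_i|$ and $\mathsf H(Z_{i+1})$ follow at once. For $v\in U_{i+1}$, the pair $(Y_u,Y_v)$ determines $X_j$, so the chain rule gives
$$\mathsf H(Y_v\mid Z_{i+1})=\mathsf H(Y_v\mid Z_i,Y_u)-\mathsf H(X_j\mid Z_i,Y_u)\le C-\frac i2-\frac12 .$$
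This establishes (5) for $i+1$.

Entropy is nonnegative, so (5) forces $U_{2C+1}=\emptyset$. Therefore
$$K\le\sum_{i=1}^{2C+1}(2h)^i\le(2h)^{2C+2}.\qquad∎$$

To apply the theorem to a gadget over $\mathbb F_p$ with overhead at most $C$, choose $y$ uniformly at random. Set $X_j=y_j$ and $Y_u=W_uy$, and measure entropy in units of $L\log p$.

If $K=h^r$ with $h\ge2$, and $s$ is as in Theorem 5, we obtain $C\ge r/4-1$. So Lemma 3 is optimal up to a constant factor. In particular, gadgets with bounded overhead cannot achieve $h=K^{o(1)}$ as $s$ grows. This limitation concerns these gadgets only. Whether every ratio $o(k)$ is W[1]-hard for Clique remains open.
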